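\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bP}{\mathbf P}
\newcommand{\sK}{\mathcal K}
\newcommand{\vep}{\varepsilon}
\newcommand{\co}{\colon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\cs}{cs}

\begin{document}

\title{The Chern--Simons series of a Seifert manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Using a product formula for integrals over configuration spaces, we evaluate to all orders the Axelrod--Singer series of any acyclic flat connection on a $3$-manifold with a fixed-point-free circle action. For Brieskorn spheres the answer is the one predicted by Witten's conjecture.
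\end{abstract}
\maketitle

The perturbative Chern--Simons series of a closed connected oriented $3$-manifold $M$ is a formal power series
\[ Z(M,\fg)=\exp(z_1\hbar+z_2\hbar^2+\cdots) \]
made from integrals over the configuration spaces of $M$ \cite{AS1,AS2,Kon,BC2}. Here $\fg$ is a flat bundle of real or complex semisimple Lie algebras, with a flat invariant nondegenerate symmetric bilinear form. The main example is the adjoint bundle of a flat connection. The bundle is required to be \emph{acyclic}, which means $H^*(M;\fg)=0$. The coefficient $z_n$, also called the $(n+1)$-loop term, is a sum over connected trivalent graphs with $2n$ vertices. The definition is recalled in section~\ref{sec-prop}.

Witten \cite{Wit} conjectured that perturbation theory around the flat connections gives the asymptotic expansion of his quantum invariants. For Seifert manifolds the quantum side is well understood \cite{Roz,LR,Hik,AHL}, and its leading terms have been compared with the one-loop prediction \cite{FG,Roz}. Rozansky \cite{Roz} found that an isolated irreducible connection contributes only a leading term and a two-loop phase. Explanations by localization of the path integral were given in \cite{BeW,BT}. The problem is to show that the configuration space integrals behave in the same way. To our knowledge they have not been matched with the quantum invariants to all orders at any irreducible connection. We solve this problem for all acyclic $\fg$.

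Suppose that the circle acts on $M$ smoothly, effectively and without fixed points. Let $e$ be the rational Euler number of $M\to M/S^1$, normalized to be $-1$ for the Hopf action on $S^3$. Orient the planes normal to the orbits so that the direction of the action, followed by such a plane, gives the orientation of $M$. The $j$-th exceptional orbit has an isotropy group of some order $p_j$, acting on the normal plane by $\zeta\mapsto\zeta^{q_j}$. Put
\[ \phi(M)=e-3\sign(e)+12\sum_j s(q_j,p_j),\qquad s(q,p)=\frac1{4p}\sum_{k=1}^{p-1}\cot\frac{\pi k}{p}\cot\frac{\pi kq}{p}. \]
Put also $\theta(\fg)=\sum_a\tr(\ad e_a\,\ad e^a)$, where $(e_a)$ and $(e^a)$ are dual bases of a fiber of $\fg$.

\begin{mainthm}\label{thm:main}
For every such $M$ and every acyclic $\fg$ on $M$,
\[ Z(M,\fg)=\exp\Big(-\frac{\theta(\fg)\,\phi(M)}{48}\,\hbar\Big). \]
In particular $z_n=0$ for all $n\ge2$.
\end{mainthm}

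Boavida de Brito and Weiss \cite{BW} recover the configurations in a product from those in the two factors, where points are allowed to collide, by gluing along combinatorial data. Their description respects the automorphism groups of the factors, and so it applies to bundles. This suggests splitting $\RR^3$ as a product, compatibly with rotations of the factors. Our product formula resembles their description, with parameters attached to the edges of a graph in place of the combinatorial data. A Seifert manifold is locally the product of a line and a plane. The plane factor disposes of the local contributions beyond two loops, and motion along the line factor disposes of the global ones. Other sources of the method are named in the last section.

Let $W_K(M)$ be the Witten--Reshetikhin--Turaev invariant for $SU(2)$ at level $K-2$, in the canonical framing, with $W_K(S^3)=\sqrt{2/K}\,\sin(\pi/K)$. Combining theorem~\ref{thm:main} with the known expansion of $W_K$ gives Witten's conjecture, to all orders, at the irreducible connections of a Brieskorn sphere.

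\begin{mainthm}\label{thm:witten}
Let $M=\Sigma(p_1,p_2,p_3)$ be a Brieskorn homology sphere. As $K\to\infty$,
\[ W_K(M)\;\sim\;\sum_\alpha c_\alpha\,e^{2\pi iK\cs(\alpha)}\,Z(M,\fg_\alpha)\big|_{\hbar=2\pi i/K}\;+\;K^{-3/2}\sum_{m\ge0}a_mK^{-m}. \]
Here $\alpha$ runs over the classes of irreducible flat $SU(2)$-connections, $\cs(\alpha)$ is the Chern--Simons invariant, $\fg_\alpha$ is the adjoint bundle with the form $\tr(xy)$, and the leading coefficients $c_\alpha$ do not depend on $K$.
\end{mainthm}

The last sum belongs to the trivial connection. That connection is not acyclic, and we prove nothing about the $a_m$.

\section{Gaussians on a product}\label{sec-gauss}

Let $V\to B$ be an oriented Euclidean vector bundle of rank $r$ with a metric connection. Mathai and Quillen \cite{MQ} construct a closed $r$-form $U_V$ on $V$ with fiber integral $1$. It is $e^{-|x|^2}$ times a universal polynomial in the fiber coordinate $x$, its covariant differential and the curvature. It changes sign with the orientation, it restricts to zero on the zero section if $r$ is odd, and
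\begin{equation}\label{eqn-thom} U_{V\oplus V'}=U_V\wedge U_{V'}. \end{equation}
For the trivial line bundle, $U_\RR=\pi^{-1/2}e^{-x^2}dx$. For a Hermitian line bundle $L$ with Euler form $\vep$, we have in a unitary frame
\[ U_L=e^{-|w|^2}\,(\vep+\nu\,Dw\wedge D\bar w),\qquad \nu=i/2\pi. \]

\begin{defn}{\rm Let $r=3$. Pull $U_V$ back along $(s,x)\mapsto sx$, where $s>0$ and $x\ne0$, and integrate over $s$. The result descends to a $2$-form $\eta$ on the bundle $S(V)$ of rays in $V$, the \emph{angular form} of the connection. It is closed, it has fiber integral $1$, and the antipodal map takes it to $-\eta$.
}\end{defn}

Let $\Gamma$ be a connected graph with vertex set $A$ and a nonempty set $E$ of oriented edges. Multiple edges are allowed, but in this section \emph{tadpoles} (edges from a vertex to itself) are not. Let $Y\subset\RR^E$ be the image of the coboundary $\RR^A\to\RR^E$. Its codimension is $N=|E|-|A|+1$. A point $y$ of $V\otimes Y$ is a map from $A$ to a fiber of $V$, up to translation and not necessarily injective. Its coordinate $y_e$ is the vector along the edge $e$.

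\begin{defn}{\rm Let $S=(0,\infty)^E$. The \emph{graph form} of $V$ is the fiber integral
\[ \Phi_V=\int_{y\in V\otimes Y}\ \bigwedge_{e\in E}U_V(s_ey_e)\quad\in\ \Omega^{rN}(S\times B). \]
Here $U_V(s_ey_e)$ is the pullback of $U_V$ along $(s,y)\mapsto s_ey_e$. The integrand has Gaussian decay in $y$, locally uniformly in $s$.
}\end{defn}

\begin{prop}\label{prop-product} $\Phi_{V\oplus V'}=\pm\,\Phi_V\wedge\Phi_{V'}$.
\end{prop}

\begin{proof} Since collisions are allowed, $(V\oplus V')\otimes Y$ is the fiber product of $V\otimes Y$ and $V'\otimes Y$ over $B$. Apply~\eqref{eqn-thom} and Fubini's theorem.
\end{proof}

\begin{lem}\label{lem-plane} For a Hermitian line bundle $L$, we have $\Phi_L=\vep^N$.
\end{lem}

\begin{proof} Work in a unitary frame and put $w=(s_ey_e)\in\CC^E$. Adjoin odd variables $\chi_e,\bar\chi_e$ to the algebra of forms. Write $\langle-\rangle$ for the coefficient of $\prod_e\bar\chi_e\chi_e$. Then
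\[ \bigwedge_eU_L(w_e)=e^{-|w|^2}\big\langle\exp(\vep\,\bar\chi^t\chi+\nu\,\bar\chi^tDw+D\bar w^t\chi)\big\rangle. \]
Locally on $S$, choose a real orthogonal matrix $(R\ \,Q)$, depending smoothly on $s$, such that the columns of $R$ span $sY$. Use the fiber coordinate $z$ given by $w=Rz$. This respects the complex orientation, and $Dw=R\,Dz+(dR)z$. Substitute
\[ \chi=R\sigma+Q\tau,\qquad\bar\chi=R\bar\sigma+Q\bar\tau. \]
The product of all the odd variables is unchanged, because $\det(R\ \,Q)^2=1$.

In the exponent, $dz$ and $d\bar z$ now occur only in the terms $\nu\,\bar\sigma^tdz$ and $d\bar z^t\sigma$. A form of top degree along the fiber must use all of these, and that uses up all of the $\sigma$ and $\bar\sigma$. Therefore $\Phi_L$ is the expectation, for a standard complex Gaussian vector $z$, of the top coefficient of
\[ \exp\big(\vep\,\bar\tau^t\tau+\nu\,\bar\tau^t\Xi z+(\Xi\bar z)^t\tau\big),\qquad\Xi=Q^tdR. \]
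For even nilpotent vectors $a$ and $b$, the expectation of $\exp(a^tz+b^t\bar z)$ is $\exp(a^tb)$. The top coefficient of $\exp(\bar\tau^tG\tau)$ is $\det G$. Hence
\[ \Phi_L=\det(\vep\cdot1_N+\nu\,\Xi\,\Xi^t). \]

Let $\lambda$ be the diagonal matrix of the $1$-forms $ds_e/s_e$. We can write $R=sR_0g$, where $R_0$ is constant and $g$ is square and invertible. So $dR=\lambda R+Rg^{-1}dg$ and $\Xi=Q^t\lambda R$. From $RR^t=1-QQ^t$ and $\lambda^2=0$ we get
\[ \Xi\,\Xi^t=-\gamma^2,\qquad\gamma=Q^t\lambda Q. \]
As $\gamma$ is a matrix of $1$-forms, moving one factor around the trace shows that $\tr\gamma^{2j}=-\tr\gamma^{2j}$ for $j\ge1$. The entries of $\gamma^2$ commute, so Newton's identities give $\det(\vep\cdot1_N-\nu\gamma^2)=\vep^N$.
\end{proof}

Now let $V$ have rank $3$. Let $S_A(V)\to B$ be the bundle of injective maps from $A$ to the fibers of $V$, modulo translations and dilations, with its Fulton--MacPherson compactification. The fibers have dimension $3|A|-4$. The direction of an edge $e$ gives a smooth map $S_A(V)\to S(V)$, and we write $\eta_e$ for the pullback of $\eta$. For trivalent $\Gamma$ we obtain a $4$-form
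\[ a_\Gamma(V)=\int_{S_A(V)/B}\ \bigwedge_{e\in E}\eta_e\quad\in\ \Omega^4(B). \]
Write $p_1(V)$ for the first Pontryagin form of the connection.

\begin{prop}\label{prop-local} If $|A|>2$, then $a_\Gamma(V)=0$. If $|A|=2$ and the three edges have the same orientation, then $a_\Gamma(V)=p_1(V)/4$.
\end{prop}

\begin{proof} Choose an orthonormal frame whose connection form vanishes at a given point of $B$. Over that point, $\eta$ is the normalized area form of $S^2$ plus a term linear in the curvature. So $a_\Gamma(V)$ is a universal $SO(3)$-invariant quadratic polynomial in the curvature. It follows that $a_\Gamma(V)=b_\Gamma\,p_1(V)$ for a constant $b_\Gamma$. We may compute $b_\Gamma$ with $V=\RR\oplus L$, where $L$ is the tautological line bundle on $\CC P^2$.

The form $\bigwedge_eU_V(s_ey_e)$ descends to the quotient of
\[ S\times\{y\in V\otimes Y\mid y\text{ is injective on }A\} \]
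by the action $(s,y)\mapsto(s/t,ty)$ of the positive reals. We integrate it over the fibers of this quotient in two ways. First use the coordinates $r_e=s_e|y_e|$ and $[y]\in S_A(V)$. In these coordinates the form extends smoothly to $[0,\infty)^E\times S_A(V)$ with Gaussian decay, so the integral converges absolutely. Integrating over the $r_e$ first gives $\pm a_\Gamma(V)$.

Alternatively, normalize $s$ to lie in the open simplex $\Delta=\{\sum s_e=1\}$ and integrate over $y$ first. The noninjective $y$ have measure zero. By proposition~\ref{prop-product} and lemma~\ref{lem-plane},
\[ a_\Gamma(V)=\pm\int_\Delta\Phi_V=\pm\int_\Delta\Phi_\RR\wedge\vep^N. \]
Here $\Phi_\RR$ is an $N$-form on $S$, whereas $\dim\Delta=N+|A|-2$. The integral is therefore zero if $|A|>2$.

If $|A|=2$, then $a_\Gamma(V)$ is the fiber integral of $\eta^3$. Let $u$ be the Euler class of the vertical tangent bundle of $S(V)$. The class $2[\eta]-u$ has fiber integral zero, so it comes from $B$. It is also odd under the antipodal map, so it vanishes. Since $u^2$ is the pullback of $[p_1(V)]$, the fiber integral of $[\eta]^3=u^3/8$ is $[p_1(V)]/4$.
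\end{proof}

\section{Propagators}\label{sec-prop}

For a finite set $A$, let $C_A$ be the Fulton--MacPherson compactification of the space of injections $A\to M$, as in \cite{AS2}. It is a compact manifold with corners. We write $C_k$ when $A=\{1,\dots,k\}$ and orient it like $M^k$. The space $C_2$ is the real blowup of $M\times M$ along the diagonal. The direction from the first point to the second identifies $\partial C_2$ with $S(TM)$. With the outward normal first, this identification preserves orientations.

There are smooth forgetful maps $C_A\to C_2$. The faces of $C_A$ of codimension one are indexed by the subsets $J\subset A$ with $|J|\ge2$. The interior of such a face fibers over the space of injections $A/J\to M$. The fiber is the interior of $S_J(T_xM)$, where $x$ is the image of $J$.

Let $\fg_1\otimes\fg_2$ be the external tensor square of $\fg$, a flat bundle on $M\times M$ and on $C_2$. Over the diagonal it has the flat section $c=\sum_ae_a\otimes e^a$. A form with values in $\fg_1\otimes\fg_2$ is \emph{antisymmetric} if it changes sign when the two points and the two tensor factors are interchanged. Let $T$ be a point or $[0,1]$. In this section a \emph{connection} $\nabla$ means a metric together with a metric connection, on the pullback of $TM$ to $T\times M$.

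\begin{defn}{\rm A \emph{propagator} over $\nabla$ is a closed antisymmetric $2$-form $P$ on $T\times C_2$, with values in $\fg_1\otimes\fg_2$, whose restriction to $T\times S(TM)$ is
\[ \eta\,c+\xi. \]
Here $\eta$ is the angular form of $\nabla$, and $\xi$ is pulled back from $T\times M$. It follows that $\xi$ is closed and takes values in the skew tensors.
}\end{defn}

\begin{expl}{\rm For a compact structure group, Axelrod and Singer use the kernel of $d^*(dd^*+d^*d)^{-1}$. They show that it is, up to sign, a propagator over the Levi-Civita connection \cite{AS2}. Arbitrary propagators appear in \cite{BC2}, and the role of $\xi$ is clarified in \cite{CS}.
}\end{expl}

\begin{lem}\label{lem-exist} Every $\nabla$ admits a propagator. Any two propagators for $T=\textup{point}$ are the two ends of a propagator for $T=[0,1]$.
\end{lem}

\begin{proof} Let $\sK$ be the complex of forms on $T\times C_2$, with values in $\fg_1\otimes\fg_2$, whose restriction to $T\times\partial C_2$ is pulled back from $T\times M$. Pullback maps the forms on $T\times M\times M$ into $\sK$. Both complexes map onto the forms on $T\times M$, and the map between the kernels is a quasi-isomorphism by excision. So $\sK$ has the cohomology of $T\times M\times M$ with coefficients in $\fg_1\otimes\fg_2$. This is zero by the K\"unneth formula.

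Extend $\eta\,c$ over a collar of $\partial C_2$ by pullback and parallel transport. Let $\rho$ be a function supported in the collar and equal to $1$ near the boundary. Then $d(\rho\eta c)$ vanishes near the boundary, so it equals $d\omega$ for some $\omega\in\sK$. The antisymmetric part of $\rho\eta c-\omega$ is a propagator.

Given $P_0$ and $P_1$, join their connections and choose a propagator $P$ over the resulting connection on $[0,1]\times M$. For $i=0,1$, the difference between $P_i$ and the restriction of $P$ to $t=i$ is an antisymmetric cocycle of $\sK$. Write it as $d\omega_i$ with $\omega_i\in\sK$ antisymmetric. Then $P+d((1-t)\omega_0+t\omega_1)$ has the required ends.
\end{proof}

We follow \cite{AS2} in using an exterior algebra to take care of signs. Over $T\times C_A$ we have the flat bundle $\Lambda(\bigoplus_{v\in A}\fg_v)$. For $u\ne v$, let $P_{uv}$ be the pullback of $P$ along the forgetful map for $(u,v)$, with its values multiplied in this algebra. Antisymmetry gives $P_{uv}=P_{vu}$. Let $P_{vv}$ be half the image of $\xi$ in $\Lambda^2\fg_v$, and put
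\[ \bP=\sum_{u<v}P_{uv}+\sum_vP_{vv}. \]
The summands commute. The monomials in them correspond to graphs with vertex set $A$, tadpoles allowed. Write $(\exp\bP)_{\textup{conn}}$ for the part of $\exp\bP$ which corresponds to connected graphs.

Let $f(x,y,z)=\langle[x,y],z\rangle$. For $A=\{1,\dots,2n\}$, let $F$ be the flat functional on the exterior algebra which is $f\otimes\cdots\otimes f$ on $\Lambda^3\fg_1\otimes\cdots\otimes\Lambda^3\fg_{2n}$ and zero in all other multidegrees. It kills the graphs which are not trivalent.

\begin{defn}{\rm For $T=\textup{point}$, the \emph{graph sums} of $P$ are
\[ I_n(P)=\frac1{(2n)!}\int_{C_{2n}}F\big((\exp\bP)_{\textup{conn}}\big),\qquad n\ge1. \]
}\end{defn}

The \emph{signature defect} of a connection $\nabla$ on $TM$ is
\[ H(\nabla)=\int_Wp_1(TW)-3\sigma(W). \]
Here $W$ is a compact oriented manifold with boundary $M$, and $TW$ has a metric connection which on a collar is the sum of the trivial connection on $\RR$ and $\nabla$. By the signature theorem and Novikov additivity, $H(\nabla)$ does not depend on these choices. If $\nabla$ is a connection over $[0,1]\times M$ with ends $\nabla_0$ and $\nabla_1$, then
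\begin{equation}\label{eqn-defect} H(\nabla_1)-H(\nabla_0)=\int_{[0,1]\times M}p_1(\nabla). \end{equation}

\begin{prop}\label{prop-variation} Let $P_0$ and $P_1$ be propagators over $\nabla_0$ and $\nabla_1$. Then
\[ I_1(P_1)-I_1(P_0)=\frac{\theta(\fg)}{48}\big(H(\nabla_1)-H(\nabla_0)\big), \]
and $I_n(P_1)=I_n(P_0)$ for $n\ge2$.
\end{prop}

\begin{proof} Join $P_0$ and $P_1$ by lemma~\ref{lem-exist}. The integrand defining $I_n$ is then a closed form on $[0,1]\times C_A$, where $A=\{1,\dots,2n\}$. By Stokes' theorem, $I_n(P_1)-I_n(P_0)$ is its integral over $[0,1]\times\partial C_A$, divided by $(2n)!$.

On the face indexed by $J$ we have
\[ \bP=\sum_{u<v\text{ in }J}\eta_{uv}\,c_{uv}+\delta(\bP'). \]
Here $\eta_{uv}$ is the angular form in the direction from $u$ to $v$, and $c_{uv}$ is the image of $c$ in $\fg_u\wedge\fg_v$. The form $\bP'$ is the analogue of $\bP$ for $A/J$. The algebra map $\delta$ is induced by the diagonal map from the fiber $\fg_x$ at the collision point to $\bigoplus_{v\in J}\fg_v$. (The terms $\xi$ for the pairs in $J$, together with the tadpoles at $J$, make up the image of the tadpole at $x$.)

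Expand the integrand accordingly. In each term the factors $\eta_{uv}$ form a graph $\Gamma$ on $J$, with all valences at most $3$. The other factors are pulled back from $[0,1]\times C_{A/J}$. We integrate first over the fibers $S_J(T_xM)$ and distinguish five cases.

(i) \emph{Some vertex $u$ of $\Gamma$ has valence $2$.} Let $v$ and $w$ be its neighbors, possibly equal. The involution $x_u\mapsto x_v+x_w-x_u$ is defined almost everywhere on the fiber and reverses its orientation. It takes $\eta_{uv}\eta_{uw}$ to $\eta_{wu}\eta_{vu}=\eta_{uv}\eta_{uw}$ and leaves the other factors alone. So the integral is zero.

(ii) \emph{Some vertex has valence at most $1$, and $|J|\ge3$.} Move that vertex along its edge, or in any direction if it is isolated. At least two points stay fixed, so this gives a nonzero tangent vector to the fiber. No edge direction changes, so the fiber integral is zero.

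(iii) \emph{There are no edges, and $|J|=2$.} The term has degree zero along the fiber $S^2$, so the integral is zero.

(iv) \emph{There is one edge, and $J=\{u,v\}$.} The fiber integral of $\eta_{uv}$ is $1$. Contracting this edge does not affect connectedness. So these terms add up to the result of applying a functional to $(\exp\bP')_{\textup{conn}}$. The factor of that functional at $x$ is
\[ \Lambda^4\fg_x\ni y\ \mapsto\ (f\otimes f)\big(c_{uv}\wedge\delta(y)\big). \]
Up to sign this is the alternating form $\sum_af(e_a,-,-)\wedge f(e^a,-,-)$, which is zero by the Jacobi identity.

(v) \emph{Every vertex of $\Gamma$ has valence $3$.} Only connected trivalent graphs occur in the integrand, so $J=A$ and there are no other factors. The fiber integral is a constant multiple of $a_\Gamma(TM)$. For $n\ge2$ it is zero by proposition~\ref{prop-local}. For $n=1$, reordering the odd generators gives
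\[ F(c_{12}^3)=-\sum_{a,b,d}f(e_a,e_b,e_d)\,f(e^a,e^b,e^d)=\theta(\fg). \]
The contribution is then $\frac1{2!}\cdot\frac{\theta(\fg)}{3!}\cdot\frac14\int p_1(\nabla)$, and we conclude by~\eqref{eqn-defect}.
\end{proof}

\begin{defn}\label{defn-series}{\rm The \emph{Chern--Simons series} is $Z(M,\fg)=\exp\big(\sum_nz_n\hbar^n\big)$, where
\[ z_1=I_1(P)-\frac{\theta(\fg)}{48}H(\nabla),\qquad z_n=I_n(P)\quad(n\ge2) \]
for any propagator $P$ over any connection $\nabla$.
}\end{defn}

\begin{rem}\label{rem-framing}{\rm Axelrod and Singer subtract a multiple of the gravitational Chern--Simons term in every degree, with the coefficient that makes the result independent of the metric. Proposition~\ref{prop-variation} determines those coefficients. Thus definition~\ref{defn-series} gives their series, up to the normalization of $\hbar$, in Atiyah's canonical framing \cite{Ati}, which has defect zero. The series for a framing of defect $H$ is obtained by multiplying by $\exp(\theta(\fg)H\hbar/48)$.
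}\end{rem}

\section{Sliding along the fibers}\label{sec-basic}

From now on $M$ has a circle action as in theorem~\ref{thm:main}. The circle acts diagonally on $M\times M$ and on each $C_A$. We write $X$ for the generating vector field on any of these spaces. It vanishes nowhere, since that is true of its projection to $M$. A form is \emph{basic} if it is invariant and its contraction $\iota_X$ with $X$ is zero.

\begin{lem}\label{lem-lift} A finite cover of the circle acts on $\fg$ by parallel transport along the orbits.
\end{lem}

\begin{proof} Parallel transport gives an action of $\RR$. One full turn acts as a flat automorphism of $\fg$ over the identity of $M$. These automorphisms form an algebraic group, namely the centralizer of the holonomy in the automorphism group of a fiber. Derivations of a semisimple Lie algebra are inner, so the Lie algebra of this group is $H^0(M;\fg)=0$. Hence the group is finite.
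\end{proof}

We use this action to define invariant and basic forms with twisted coefficients. The Cartan formula for the Lie derivative holds for them, because the action is by parallel transport.

\begin{lem}\label{lem-gysin} The complex $\Omega_b$ of basic forms on $M\times M$ with values in $\fg_1\otimes\fg_2$ is acyclic.
\end{lem}

\begin{proof} The complex of all forms is acyclic. By averaging, so is the complex $\Omega_{\textup{inv}}$ of invariant forms. Choose an invariant $1$-form $\kappa$ with $\kappa(X)=1$. For basic $\beta$ we have $\iota_X(\kappa\wedge\beta)=\beta$, so there is an exact sequence
\[ 0\to\Omega_b^*\to\Omega^*_{\textup{inv}}\xrightarrow{\ \iota_X\ }\Omega_b^{*-1}\to0. \]
It gives $H^{k-1}(\Omega_b)\cong H^{k+1}(\Omega_b)$ for all integers $k$. These groups vanish in negative degrees, and therefore in all degrees.
\end{proof}

Choose an invariant metric on $M$ in which $X$ has length $1$. Then $TM=\RR X\oplus L$, where $L$ is an oriented plane bundle. Give $\RR X$ the trivial connection. Give $L$ an invariant metric connection in which the covariant derivative along $X$ is the Lie derivative. Such a connection exists: for any invariant metric connection the two derivatives differ by a skew endomorphism, and we can add that endomorphism multiplied by the $1$-form dual to $X$. Equivalently, the connection on $L$ is pulled back from the tangent bundle of the orbifold $\Sigma=M/S^1$. We call the sum $\nabla^X$.

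\begin{prop}\label{prop-basic} There is a basic propagator $P$ over $\nabla^X$. It satisfies $I_n(P)=0$ for all $n\ge1$.
\end{prop}

\begin{proof} On the frame bundle, the connection form of $\nabla^X$ is invariant and vanishes on the lift of $X$. So it is basic, and its curvature is basic too. The Thom form is built from these two and the coordinates of $\RR^3$. It follows that the angular form $\eta$ is basic on $S(TM)=\partial C_2$.

Repeat the construction of lemma~\ref{lem-exist} with an invariant collar and an invariant function $\rho$. Then $\rho\eta c$ is basic. Its differential vanishes near $\partial C_2$, so it is a closed basic form on $M\times M$. By lemma~\ref{lem-gysin} it equals $d\omega$ for a basic $\omega$ on $M\times M$. The antisymmetric part $P$ of $\rho\eta c-\omega$ is a basic propagator, and its boundary term $\xi$ is basic as well.

The forgetful maps are equivariant, so $\iota_X$ kills every $P_{uv}$ on $C_{2n}$, including the tadpoles. It therefore kills the integrand of $I_n(P)$. This integrand has top degree and $X$ vanishes nowhere, so the integrand is identically zero.
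\end{proof}

\section{Dedekind sums}\label{sec-dedekind}

It remains to calculate one signature defect. We use the following case of the signature theorem for orbifolds \cite{Kaw}. Let $N$ be a closed oriented $4$-orbifold whose singular points are isolated and cyclic. Suppose that the $j$-th point has the oriented model $\CC^2/(\ZZ/p_j)$ with weights $(a_j,b_j)$. Then
\begin{equation}\label{eqn-orbsign}
\sigma(N)=\frac13\int_Np_1(TN)-\sum_j\frac1{p_j}\sum_{k=1}^{p_j-1}\cot\frac{\pi ka_j}{p_j}\cot\frac{\pi kb_j}{p_j}.
\end{equation}

\begin{lem}\label{lem-phi} $H(\nabla^X)=\phi(M)$.
\end{lem}

\begin{proof} Let $D$ be the mapping cylinder of $M\to\Sigma$. It is an orbifold disk bundle $\pi\co D\to\Sigma$ with oriented boundary $M$. Its rational second homology is generated by $\Sigma$, which has self-intersection $e$. So $\sigma(D)=\sign(e)$.

Split $TD$ as the sum of the vertical bundle and $\pi^*T\Sigma$. On $\pi^*T\Sigma$ use the pulled-back connection. On the vertical bundle use a metric connection for which the outward normal and $X$ are parallel on a collar. The sum is the extension of $\nabla^X$ required in the definition of $H$. Its Pontryagin form is the sum of the squares of the two Euler forms. The Euler form of $\pi^*T\Sigma$ comes from a surface, so its square is zero. The vertical Euler form is supported away from the boundary and has integral $1$ over a general fiber. It is thus Poincar\'e dual to $\Sigma$, and $\int_Dp_1(TD)=e$.

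The $j$-th exceptional orbit has a neighborhood $(S^1\times\CC)/(\ZZ/p_j)$, where the action is $(w,z)\mapsto(\zeta^{-1}w,\zeta^{q_j}z)$. It gives a singular point of $D$ with weights $(-1,q_j)$. Choose a smooth $W$ with boundary $M$ and apply~\eqref{eqn-orbsign} to $D\cup(-W)$. By additivity of the signature,
\[ \big(e-3\sign(e)\big)-H(\nabla^X)=-12\sum_js(q_j,p_j).\qedhere \]
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}] By proposition~\ref{prop-variation} we may compute $Z(M,\fg)$ with any propagator. Take the one from proposition~\ref{prop-basic}. Then $z_n=0$ for $n\ge2$, and $z_1=-\theta(\fg)H(\nabla^X)/48$. Now use lemma~\ref{lem-phi}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:witten}] Put $p=p_1p_2p_3$, and orient $M$ as the link of the singularity $x_1^{p_1}+x_2^{p_2}+x_3^{p_3}=0$. The circle acts on $x_j$ with weight $p/p_j$. The Euler number is $-1/p$. The exceptional orbit $x_j=0$ has isotropy of order $p_j$ and normal coordinate $x_j$. Hence
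\[ \phi(M)=3-\frac1p+12\sum_{j=1}^3s(p/p_j,p_j). \]
With this same number $\phi(M)$, the expansion of \cite{LR,Hik} reads
\[ W_K(M)\sim e^{-\pi i\phi(M)/2K}\sum_\alpha c_\alpha\,e^{2\pi iK\cs(\alpha)}+K^{-3/2}\sum_{m\ge0}a_mK^{-m}, \]
where the $c_\alpha$ are independent of $K$. The bundles $\fg_\alpha$ are acyclic \cite{FS}. The Killing form of $\mathfrak{su}(2)$ is $4\tr(xy)$, so $\theta(\fg_\alpha)=12$. By theorem~\ref{thm:main}, $Z(M,\fg_\alpha)=\exp(-\phi(M)\hbar/4)$. At $\hbar=2\pi i/K$ this is the factor in front of the first sum.
\end{proof}

\begin{rem}{\rm The substitution $\hbar=2\pi i/K$ is forced by the dependence on framings, which is the same for all manifolds. In a framing of defect $H$, the invariant $W_K$ is multiplied by $\exp(-2\pi i(3-6/K)H/24)$. The part of this which depends on $K$ is $\exp(\pi iH/2K)$. By remark~\ref{rem-framing}, the series is multiplied by $\exp(H\hbar/4)$.
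}\end{rem}

\begin{expl}{\rm The Poincar\'e sphere $\Sigma(2,3,5)$ has $\phi=3-\frac1{30}+12(\frac1{18}+\frac15)=\frac{181}{30}$. At both of its irreducible flat $SU(2)$-connections, the Chern--Simons series is therefore $\exp(-181\hbar/120)$.
}\end{expl}

\section{Relations with earlier work, and a question}

The Stokes argument in proposition~\ref{prop-variation} is that of Kontsevich \cite{Kon} and Axelrod--Singer \cite{AS2}. It leaves one universal constant in each degree, known as the anomaly; see \cite{Les} for its history. Khoroshkin and Willwacher \cite{KW} determined the corresponding element of the graph complex up to gauge equivalence, by equivariant localization. So we claim no priority for the vanishing of the higher constants. Proposition~\ref{prop-local} supplies it graph by graph, for the particular angular forms that we need.

Gaussian propagators with edge parameters, and their factorization over the coordinate directions, are used by Gaiotto, Kulp and Wu \cite{GKW}. The flat case $\vep=0$ of lemma~\ref{lem-plane} is the non-renormalization theorem of Balduf and Gaiotto \cite{BG}; see also Wang and Williams \cite{WW}. The form $\Phi_\RR$ is identified with a Pfaffian in \cite{BH}. Proposition~\ref{prop-basic} may be seen as a counterpart, for configuration spaces, of the localization in \cite{BeW}.

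Acyclicity entered through lemmas~\ref{lem-exist}, \ref{lem-lift} and~\ref{lem-gysin}, and we have no result without it. Suppose that $\fg$ belongs to a smooth compact family of irreducible connections on a Seifert manifold. The graphs then acquire legs labeled by classes in $H^*(M;\fg)$, and not all of these classes have basic representatives. The localization formula of \cite{BeW} suggests that the graph sums should produce the $\hat A$-class of the family. Can this be deduced from proposition~\ref{prop-product}? For the product of a surface and a circle, a positive answer would lead from configuration space integrals to the Verlinde formula.

\end{document}
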